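\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hB}{\hat{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

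\begin{document}
\title{Sharp hitting estimates and curvature bounds for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Brownian motion on a noncollapsed Ricci flow, started at a point of curvature scale $r_0$, reaches curvature scale $\eps$ with probability at most $C(\eps/r_0)^2$. This is optimal, and removes the loss in the exponent from the estimate of Choi-Haslhofer. We also prove an $L^2$ curvature bound along Brownian paths, and extend the path-space gradient estimate to the singular points of noncollapsed limit flows.\\
The main step is a sharp form of Bamler's codimension four theorem in all dimensions. It is based on a Hardy-type inequality for the Lichnerowicz heat operator, which holds both on flat cones and on shrinking cylinders.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold of dimension $n\geq 3$, and let $(g_t)_{t\in I}$ be a solution of the Ricci flow
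\begin{equation}
\partial_t g_t=-2\Rc(g_t).
\end{equation}
Haslhofer and Naber \cite{HN} showed that this equation is equivalent to the estimate
\begin{equation}\label{grad}
|\nabla_x \EE_x[F]|\leq \EE_x\big[|\nabla^\parallel F|\big]
\end{equation}
for cylinder functions $F$ of Brownian motion on space-time, and proposed \eqref{grad} as a definition of weak solutions. Choi and Haslhofer \cite{CH2} verified it at the regular points of the noncollapsed limit flows constructed by Bamler \cite{Bam1,Bam2,Bam3}. Their proof rests on a hitting estimate: for every $\delta>0$, Brownian motion reaches curvature scale $\eps$ with probability at most $C_\delta\,\eps^{2-\delta}$. For Ricci-flat manifolds the loss $\delta$ is not needed \cite{CH1}, thanks to the work of Jiang and Naber \cite{JN}.

\bigskip

The purpose of this paper is to remove the loss for general Ricci flows. For a space-time point $x=(p,t)$ we write $\tf(x)=t$. We denote by $d\nu_{x;s}=K(x;\cdot,s)\,d\mathrm{Vol}_{g_s}$ the conjugate heat kernel measure, by $\cN_x(\tau)$ the Nash entropy, and by $X_\tau$ Brownian motion, which under $\PP_x$ has law $\nu_{x;t-\tau}$. The curvature scale $r_{\Rm}(x)$ is the largest $s$ such that $|\Rm|\leq s^{-2}$ on $B_{g_t}(p,s)\times[t-s^2,t]$, and $\cS_\eps=\{r_{\Rm}\leq\eps\}$. Bamler's parabolic ball $P^*(x;s)$ consists of all $y$ with $|\tf(y)-t|\leq s^2$ and $d_{W_1}(\nu_{x;t-s^2},\nu_{y;t-s^2})<s$. Our only assumption is that at some point $x_0=(p_0,t_0)$ we have
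\begin{equation}\label{hyp}
(t_0-2r^2,t_0]\subseteq I,\qquad \cN_{x_0}(r^2)\geq -Y.
\end{equation}

\begin{theorem}[sharp hitting estimate]\label{thm_hit}
There is a constant $C=C(n,Y)<\infty$ such that if \eqref{hyp} holds and $r_{\Rm}(x_0)\geq r_0$ for some $r_0\in(0,r]$, then for all $\eps>0$ we have
\begin{equation}\label{hit}
\PP_{x_0}\big[X_\tau\in \cS_\eps\cap P^*(x_0;r)\textrm{ for some }\tau\in[0,r^2]\big]\leq C\,\frac{\eps^2}{r_0^2}.
\end{equation}
Moreover,
\begin{equation}\label{L2path}
\EE_{x_0}\left[\int_0^{r^2}|\Rm|^2(X_\tau)\,1_{P^*(x_0;r)}(X_\tau)\,d\tau\right]\leq \frac{C}{r_0^2}.
\end{equation}
\end{theorem}

The assumptions of \cite[Theorem 1.4]{CH2} imply \eqref{hyp}, with $Y$ replaced by a constant that also depends on $n$ and $r/r_0$. Hence \eqref{hit} is that theorem with $\delta=0$. For $n\geq 4$ the dependence on both $\eps$ and $r_0$ is optimal, see Remark \ref{rem_sharp}. For limit flows we obtain:

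\begin{corollary}[Ricci limit flows]\label{cor_lim}
Let $\cX$ be a noncollapsed Ricci limit flow over $(-T,0)$. Then Theorem \ref{thm_hit} holds at every regular point $x_0$ with $\tf(x_0)-2r^2>-T$. Moreover, at every point $x\in\cX_t$, regular or singular, we have
\begin{equation}\label{gradall}
\limsup_{\cX_t\ni y\to x}\frac{|\EE_y[F]-\EE_x[F]|}{d_t(x,y)}\leq \EE_x\big[|\nabla^\parallel F|\big]
\end{equation}
for all $F=f(X_{\tau_1},\ldots,X_{\tau_m})$ with $f$ bounded, Lipschitz and compactly supported, and $0<\tau_1<\ldots<\tau_m<T+t$.
\end{corollary}

In particular, at a regular point one may discard from the right hand side of \eqref{grad} all paths that hit $\cS_\eps\cap P^*(x_0;r)$, at the cost of an error $C\|\nabla^\parallel F\|_\infty\,\eps^2/r_0^2$. Noncollapsing cannot be omitted, see Remark \ref{rem_coll}.\\

The loss in \cite{CH2} comes from Bamler's codimension four theorem \cite{Bam3}, which covers $\cS_\eps$ by $C_\delta\,\eps^{2-n-\delta}$ parabolic balls of radius $\eps$. Most of our work goes into the following improvement.

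\begin{theorem}[sharp codimension four estimate]\label{thm_codim}
There is a constant $C=C(n,Y)<\infty$ such that if \eqref{hyp} holds, then for $\eps\leq r/10$ the set $\cS_\eps\cap P^*(x_0;r)$ has space-time volume at most $C\eps^4r^{n-2}$, and can be covered by $C(r/\eps)^{n-2}$ many $P^*$ parabolic balls of radius $\eps$. Moreover,
\begin{equation}\label{L2}
\int_{P^*(x_0;r)}\big(|\Rm|^2-C|\Rc|^2\big)_+\,d\mathrm{Vol}_{g_t}\,dt\leq Cr^{n-2}.
\end{equation}
\end{theorem}

The volume bound was proved for $n=4$ by Fang and Li \cite{FL2}, under a global entropy bound, and by Fluck \cite{Flu} with a different argument for K\"ahler surfaces. To the best of our knowledge it is new for every $n\geq 5$. Estimate \eqref{L2} is a parabolic counterpart of the $L^2$ bound of Jiang and Naber \cite{JN}. The Ricci term is necessary, as the flow on $S^2\times T^{n-2}$ shows. For flows with bounded scalar curvature, $L^2$ bounds on time-slices were recently obtained for $n\leq 7$ by Huang and Zhang \cite{HZ}. We do not address integral curvature bounds on time-slices, or the rectifiability conjecture from \cite{FL2}.\\

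Our strategy has its origin in the elliptic theory. We bound the content of neck regions by induction on scales, using splitting maps, as in \cite{JN}. We control the degeneration of these maps by heat kernel integrals of their Hessians, as in \cite{CJN}, and we finish by an induction on the entropy, as in \cite{NV,JN}. Under Ricci flow there are two kinds of necks, modelled on $\R^{n-4}\times\R^4/\Gamma$ and on $\R^{n-2}\times S^2$. Fang and Li \cite{FL2} treat the second kind by a {\L}ojasiewicz inequality, and the first kind for $n=4$, where no splitting map is needed.

We treat both kinds at once by a linear argument. The Hessian of a solution of the heat equation solves the Lichnerowicz heat equation exactly, and on both models this operator satisfies a Hardy-type inequality. This bounds the Hessian on a neck by its values near the boundary of the neck, and takes the place of the superconvexity estimates of \cite{JN}. A further difficulty, emphasized in \cite{FL1,Flu}, is that being close to a cone gives no information about the future. We deal with this by measuring distances to a neck only backwards in time.\\

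The paper has two further sections. Section \ref{sec_codim} contains the proof of Theorem \ref{thm_codim} (sharp codimension four estimate). In Section \ref{sec_BM}, we deduce Theorem \ref{thm_hit} (sharp hitting estimate) and Corollary \ref{cor_lim} (Ricci limit flows).

\section{Sharp codimension four estimate}\label{sec_codim}

\subsection{Notation and preliminaries}

We normalize $t_0=0$ and $r=1$, and write $P^*=P^*(x_0;1)$. We may assume that $I$ is closed on the right. Constants $C,c$ depend only on $n$ and $Y$, unless indicated otherwise. Integrals without a measure, and volumes $|A|$, refer to $d\mathrm{Vol}_{g_t}dt$. We write $\Box=\partial_t-\Delta$. By the maximum principle, $R\geq -n$ for $t\geq -3/2$.

We use a version of the space-time distance of Fang and Li \cite{FL1}. For points $x,y$ at times $\geq -3/2$, and $t=\max(\tf(x),\tf(y))$, let $d(x,y)$ be the minimum of $1/2$ and
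\[
\inf\big\{s>0\,:\,s^2\geq|\tf(x)-\tf(y)|,\ \ d_{W_1}(\nu_{x;t-s^2},\nu_{y;t-s^2})\leq s\big\}.
\]
By monotonicity of the $W_1$-distance \cite[Lemma 2.7]{Bam1} this is a metric, and for small $s$ its balls satisfy $B(x,s)\subseteq P^*(x;s)\subseteq B(x,2s)$. Solutions of the heat equation with $|\nabla u|\leq 1$ are $1$-Lipschitz for $d$. We set $B_-(x,s)=B(x,s)\cap\{\tf\leq\tf(x)\}$ and $\ell=\min(r_{\Rm},1/10)$. Since $d(x,w)\leq\max(\sqrt{\tau},d_{W_1}(\nu_{x;\tf(w)},\delta_w))$ for $\tau=\tf(x)-\tf(w)\geq0$, the variance bound \cite[Corollary 3.7]{Bam1} gives for all $x$ that
\begin{equation}\label{conc}
\EE_x[d(x,X_\tau)]\leq C\sqrt{\tau}.
\end{equation}

Apart from Brownian paths, only points within distance $1/4$ of $P^*$ will occur. At such points $-C\leq\cN_x(\tau)\leq 0$ whenever $\tf(x)-\tau\geq-3/2$, and $\cN_x$ is nonincreasing \cite[Proposition 5.2, Corollary 5.11]{Bam1}. For such points and $s\leq 1/10$ we have
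\begin{gather}
K(x;y)\leq C\,d(x,y)^{-n},\label{kernel}\\
c\,s^{n+2}\leq|B_-(x,s)|\leq|B(x,s)|\leq Cs^{n+2},\label{vol}\\
\ell(x)\leq C\big(\ell(y)+d(x,y)\big).\label{lip}
\end{gather}
Indeed, \eqref{kernel} follows from the Gaussian bound \cite[Theorem 7.2]{Bam1}. The upper bound in \eqref{vol} is \cite[Theorem 9.8]{Bam1}, and the lower bound follows from \eqref{conc} and \eqref{kernel}. For \eqref{lip}, note that $\cN_x(c\ell(x)^2)$ is close to zero \cite[Theorem 10.4]{Bam1}. The same then holds at nearby points \cite[Corollary 5.11]{Bam1}, where $\eps$-regularity \cite[Theorem 10.2]{Bam1} applies.

By \eqref{vol} the metric $d$ is doubling, and by \cite[Theorem 9.11]{Bam1} we can cover $P^*$ by $C(s)$ balls of radius $s$. On $B_-(x,c\ell(x))$ the flow has bounded geometry at scale $\ell(x)$ \cite[Corollary 9.6]{Bam1}, so interior parabolic estimates are available there. Finally, Bamler's codimension four theorem gives
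\begin{equation}\label{L3}
\int_{B(x,s)}\ell^{-3}\leq Cs^{n-1}.
\end{equation}

\bigskip

A \emph{model} is one of the following flows, defined for $t<0$ and equipped with the conjugate heat kernel based at the origin at time $0$:
\begin{itemize}
\item a static \emph{cone} $\R^k\times\R^4/\Gamma$, where $k=n-4$ and $\Gamma\subset \mathrm{O}(4)$ is nontrivial and acts freely on $S^3$;
\item a shrinking \emph{cylinder} $\R^k\times S^2$ or $\R^k\times\R P^2$, where $k=n-2$.
\end{itemize}
We denote by $\cR$ the regular part of its space-time, and by $\pi:\cR\to\R^k$ the projection. On cones we let $b$ be the distance to $\R^k\times\{0\}$, and on cylinders we let $b=\sqrt{-t}$.

A point is \emph{$\delta$-close} to a flow at scale $s$ if, after rescaling $s$ to $1$ and shifting its time to $0$, the $\mathbb{F}$-distance \cite{Bam2} over $[-\delta^{-1},0]$ is less than $\delta$. We call $(z,s)$ a \emph{$\delta$-neck} if $s\leq\delta$ is dyadic, i.e.\ a power of two, and $z$ is $\delta$-close to a model at scale $s$. For small $\delta$, only finitely many models can occur, since cones with $|\Gamma|\to\infty$ collapse. Also, the \emph{type} of a neck (cone or cylinder) is then well defined, and agrees at consecutive dyadic scales. We set
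\[
\hB(z,s)=B_-(z,s)\ \textrm{ for cone type},\qquad \hB(z,s)=B(z,s)\ \textrm{ for cylinder type}.
\]
By Lebesgue's density theorem, any union of such sets agrees up to a null set with the union of their interiors. In particular it is measurable, and up to a null set it is a countable union.

We need three results of Bamler, for which we use the numbering of the current version of \cite{Bam3}.

\smallskip
\noindent(B1) \emph{Compactness} (\cite[Theorem 9.31]{Bam2}, \cite[Theorems 2.4, 2.5, 2.10]{Bam3}). Noncollapsed pointed flows subconverge in the $\mathbb{F}$-sense, and the Nash entropy converges. The regular part of the limit has full measure in each time-slice and determines the limit. There are time-preserving embeddings $\psi_i$ of an exhaustion of the regular part, under which the metrics, time vector fields and heat kernels converge smoothly, and distances converge at almost every time.

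\smallskip
\noindent(B2) \emph{Rigidity} (\cite[Theorem 2.18]{Bam3}). If the Nash entropies at the base points converge to a constant function of $\tau$, then the limit is a metric soliton. In particular, it is isometric to all of its parabolic rescalings.

\smallskip
\noindent(B3) \emph{Stratification} (\cite[Theorem 2.25]{Bam3}). Let $s\leq\xi\leq1/2$ and $\sigma\in(0,1)$. The points of $B(x,s)$ that are not $\xi$-close to $\R^n$ or to a model at any scale in $[\sigma s,s]$ can be covered by $C(\xi)\sigma^{5/2-n}$ sets of diameter at most $\sigma s$.

\smallskip
Here, (B3) is the estimate for the stratum of dimension $n-3$. We have used that the limit solitons that split off $\R^{n-2}$, and the static limit cones that split off $\R^{n-4}$, are $\R^n$ or models. This holds because the remaining factor is a smooth two-dimensional shrinker, or a cone over a smooth Einstein three-manifold; see \cite[Addendum 2.9]{Bam3} and \cite[Section 1]{FL2}.

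\subsection{Analysis on necks}

The lemmas in this subsection are scale invariant. When we rescale a neck $(z,s)$ so that $s=1$ and $\tf(z)=0$, we rescale $d$ and $\ell$ accordingly. Along a sequence of $\delta_i$-necks with $\delta_i\to0$ we then have $R\geq-o(1)$.

\begin{lemma}[convergence near necks]\label{lem_conv}
Let $(z_i,1)$ be rescaled $\delta_i$-necks of the same type, with $\delta_i\to 0$. After passing to a subsequence they converge to a model, and the following holds.
\begin{itemize}
\item[(a)] Set $\|w\|=|\pi(w)|+|\tf(w)|^{1/2}+b(w)$. For $w,w'$ in any compact subset of $\cR$ and $i$ large,
\begin{gather*}
c\,b(w)\leq\ell(\psi_iw)\leq Cb(w),\qquad c\|w\|\leq d(z_i,\psi_iw)\leq C\|w\|,\\
d(\psi_iw,\psi_iw')\leq C\big(|\pi(w)-\pi(w')|+|\tf(w)-\tf(w')|^{1/2}+b(w)+b(w')\big).
\end{gather*}
\item[(b)] For all $L<\infty$ and $\sigma>0$ there is a compact set $\cK\subset\cR$ such that for $i$ large we have $|\hB(z_i,L)\setminus\psi_i(\cK)|\leq\sigma$, and $B_-(y,\sigma)$ meets $\psi_i(\cK)$ for every $y\in\hB(z_i,L)$.
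\end{itemize}
\end{lemma}

\begin{proof}
By (B1) and the variance bound, the $W_1$-distances between conjugate heat kernels converge at almost every time. Hence $d$ converges to the corresponding distance on the model, where the stated bounds follow from the explicit form of the heat kernel. The lower bound for $\ell$ follows from smooth convergence, and so does the upper bound on cylinders. If the upper bound failed on a cone, then the ball of radius $2b(w)$ around $w$ would be a smooth limit, although it contains a singular point. This proves (a).

For (b), let $v$ be the heat flow on the model that starts at time $t_*=-4L^2$ from a nonzero bump function $0\leq\beta\leq1$ supported in $\cR$. Let $v_i$ be the heat flow of $\beta\circ\psi_i^{-1}$, so that $v_i\circ\psi_i\to v>0$. Fix $w\in\cR$ at time $-L^2$. By the variance bound, there is a $g_{-L^2}$-ball of bounded radius around $\psi_iw$ that carries half of $\nu_{y;-L^2}$ for every $y\in B(z_i,L)$. By the gradient estimate \cite[Theorem 4.1]{Bam1}, $v_i$ has a positive lower bound on this ball, uniformly in $i$. Hence it also has one on $B(z_i,L)$. Now,
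\[
\int_{M_i} v_i\,d\mathrm{Vol}_t+\int_{t_*}^t\int_{M_i} Rv_i\,d\mathrm{Vol}_{t'}\,dt'=\int_{M_i} v_i\,d\mathrm{Vol}_{t_*}.
\]
The same identity holds for $v$ on $\cR$ when $t<0$. On cylinders it also holds for $t\geq0$, with empty time-slices, since the mass of $v$ is proportional to $|t|$. Subtract the two identities and use $R\geq-o(1)$. We see that the space-time integral of $v_i$ over $\hB(z_i,L)\setminus\psi_i(\cK)$ is as small as we like, provided $\cK$ and then $i$ are large. This gives the volume bound. The last assertion follows from the volume bound for $L+1$ and \eqref{vol}.
\end{proof}

By (a) and \eqref{lip} we have $\ell(z_i)\to0$. Thus there is a constant $C_1$ such that $\ell\leq C_1s$ on $\hB(z,s)$ for every $\delta$-neck with $\delta$ small.\\

We call an $\R^k$-valued map $u$ \emph{$\Lambda$-admissible} for $(z,s)$ if it is defined on $M$ for all times $t\geq\tf(z)-\Lambda s^2$, and its components satisfy $\Box u^\alpha=0$ and $|\nabla u^\alpha|\leq 1$. We write $T$ for the matrix $\langle\nabla u^\alpha,\nabla u^\beta\rangle-\delta^{\alpha\beta}$. The Bochner formula gives
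\begin{equation}\label{bochner}
\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad |\Box T|\leq 2|\nabla^2u|^2.
\end{equation}

\begin{lemma}[splitting maps]\label{lem_split}
There is a constant $C_2\geq1$ such that for all $L<\infty$ and $\kappa>0$ there are $\Lambda\geq L^2$ and $\delta>0$ for which the following holds on every rescaled $\delta$-neck $(z,1)$.
\begin{itemize}
\item[(a)] There is a $2\Lambda$-admissible map with $\int_{\hB(z,L)}|T|\leq\kappa$.
\item[(b)] Every $\Lambda$-admissible map satisfies $\int_{\hB(z,L)}|\nabla^2u|^2\leq\kappa$.
\item[(c)] If $u$ is $\Lambda$-admissible and $\int|T|\,d\nu_{z;-1}\leq1/2$, then for $y,y'\in\hB(z,L)$,
\[
d(y,y')\leq C_2\big(|u(y)-u(y')|+|\tf(y)-\tf(y')|^{1/2}+\ell(y)+\ell(y')\big)+\kappa.
\]
For cylinder type, the time difference can be omitted.
\end{itemize}
\end{lemma}

\begin{proof}
To prove (b) and (c), consider sequences $\Lambda_i\to\infty$ and $\delta_i\to0$. The maps $(u_i-u_i(z_i))\circ\psi_i$ subconverge smoothly to an ancient solution $u_\infty$ on $\cR$ with bounded gradient. We claim that $u_\infty$ is an affine function of $\pi$.

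On a cone, $u_\infty$ lifts to a Lipschitz solution on $\R^n$, since the singular set is removable. It is therefore affine, and $\Gamma$ fixes no nonzero vector in $\R^4$. On a cylinder, the part of $u_\infty$ that has mean zero on the spheres is $O(|t'|^{1/2})$ at time $t'$. From time $t'$ to time $t$ it decays by the factor $t/t'$, because the first eigenvalue of the sphere is $1/|t|$. Letting $t'\to-\infty$, we see that it vanishes, and the Euclidean Liouville theorem proves the claim.

Since $|\nabla^2u_i|\leq C/\ell$, assertion (b) now follows from \eqref{L3} and Lemma \ref{lem_conv}(b). Under the assumption of (c), the constant matrix $T_\infty$ has norm at most $1/2$, so
\[
|\pi(w)-\pi(w')|\leq2|u_\infty(w)-u_\infty(w')|.
\]
Move $y$ and $y'$ by an arbitrarily small distance into $\psi_i(\cK)$, using Lemma \ref{lem_conv}(b). Then (c) follows from Lemma \ref{lem_conv}(a) and \eqref{lip}. On cylinders we also use that $|\tf|^{1/2}=b$.

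Now fix $\Lambda$, consider again $\delta_i\to0$, and choose a time $t_*<-2\Lambda$ at which distances converge. Let $\cK_i$ be a sufficiently slow compact exhaustion of $\cR_{t_*}$, and let $u_i^\alpha$ be the heat flow of the $1$-Lipschitz function
\[
\min_{q\in\cK_i}\big(\pi^\alpha(q)+d_{g_{t_*}}(\psi_iq,\cdot)\big).
\]
These initial data converge to $\pi^\alpha$. By convergence of the heat kernels and the variance bound, $u_i\circ\psi_i$ converges to the heat flow of $\pi$, which is $\pi$. Since $T$ is bounded, (a) follows from Lemma \ref{lem_conv}(b).
\end{proof}

From now on we fix
\[
a=\frac{1}{120\,C_2}.
\]
Recall that the Hessian of any solution of the heat equation lies in the kernel of the Lichnerowicz heat operator $P=\nabla_t-\Delta-2\Rm$. Here $\nabla_t$ is the metric-compatible time derivative, and $\Rm$ acts on symmetric $2$-tensors so that $\Rm(g)=\Rc$. On cones, $P$ is the heat operator, and we let it act on all tensors.

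\begin{lemma}[Hardy-type inequalities]\label{lem_hardy}
On every model, each compactly supported symmetric $2$-tensor $h$ on $\cR$ satisfies
\begin{equation}\label{hardy1}
\int b^{-2}|h|^2\leq4\int b^2|Ph|^2.
\end{equation}
On cones, each compactly supported $\Lambda^2$-valued $2$-form $h$ satisfies
\begin{equation}\label{hardy2}
\int|h|^2\leq C\int b^4|Ph|^2+C\int b^2|dh|^2.
\end{equation}
On cones, both inequalities also hold with all integrals restricted to $\{t\leq t_1\}$, for any $t_1<0$.
\end{lemma}

\begin{proof}
On a cone we lift to $\R^k\times(\R^4\setminus\{0\})$. The boundary terms at $t_1$ below have a favourable sign. By Hardy's inequality in $\R^4$,
\[
\int\langle Ph,h\rangle\geq\int|\nabla h|^2\geq\int b^{-2}|h|^2,
\]
and \eqref{hardy1} follows by Cauchy-Schwarz.

For \eqref{hardy2}, write $h=\bar h+h'$, where $\bar h$ is the componentwise average over the spheres in $\R^4$. This averaging commutes with $P$. We use the Hardy inequality $\int b^2|\partial_bf|^2\geq4\int|f|^2$. Since the first eigenvalue of $S^3$ is $3$, it gives $\int b^2|\nabla h'|^2\geq7\int|h'|^2$. Hence, using $\Delta b^2=8$,
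\[
\int b^2\langle Ph',h'\rangle\geq\int b^2|\nabla h'|^2-4\int|h'|^2\geq\frac37\int b^2|\nabla h'|^2,
\]
and so $\int|h'|^2+\int b^2|\nabla h'|^2\leq C\int b^4|Ph|^2$. Next,
\[
d\bar h=db\wedge\partial_b\bar h+\sum_\alpha d\pi^\alpha\wedge\partial_\alpha\bar h.
\]
The first term is odd on each sphere and the second is even, so they are orthogonal in $L^2$. For any $2$-form $\omega$, the mean of $|\zeta\wedge\omega|^2$ over $\zeta\in S^3$ is at least $|\omega|^2/2$. Therefore,
\[
4\int|\bar h|^2\leq\int b^2|\partial_b\bar h|^2\leq2\int b^2|d\bar h|^2\leq C\int b^2\big(|dh|^2+|\nabla h'|^2\big),
\]
which proves \eqref{hardy2}.

On a cylinder we lift to $\R^k\times S^2$, set $\tau=-t$, and identify the time-slices by $\nabla_t$-parallel transport. Then $\Delta+2\Rm=\Delta_{\R^k}+\tau^{-1}\mathcal{L}$, for a fixed self-adjoint elliptic operator $\mathcal{L}$ on the unit sphere. On multiples of the metric of $S^2$ we have $\mathcal{L}=\frac12\Delta_{S^2}+1$, with eigenvalues $1,0,-2,\ldots$ On the orthogonal complement the curvature term is nonpositive. Hence every eigenvalue $\lambda$ of $\mathcal{L}$ satisfies $\lambda=1$ or $\lambda\leq0$.

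Expand $h$ in eigensections, take the Fourier transform in $\R^k$ with frequency $\zeta$, and write a coefficient as $\tau^{-1/2}f(\log\tau)$. Since the volume form is proportional to $\tau$, inequality \eqref{hardy1} reduces to
\[
\int|f|^2\,dv\leq4\int|-f'+qf|^2\,dv,\qquad q(v)=\tfrac12-\lambda+|\zeta|^2e^v.
\]
The integral on the right equals $\int\big(|f'|^2+(q^2+q')|f|^2\big)\,dv$. For $\lambda=1$ we have $q^2+q'=\frac14+|\zeta|^4e^{2v}$, and for $\lambda\leq0$ we have $q\geq\frac12$ and $q'\geq0$. This finishes the proof.
\end{proof}

We now transfer these inequalities to unions of necks. For a set $Z$ of $\delta$-necks of the same type, let
\[
\cG(Z)=\bigcup_{(z,s)\in Z}\hB(z,s)\cap\{\ell>as\},\qquad
\cG_L(Z)=\bigcup_{(z,s)\in Z}\hB(z,Ls)\cap\{s/L\leq\ell\leq Ls\}.
\]

\begin{lemma}[absorption]\label{lem_abs}
There is a constant $L_0=L_0(n,Y)$ such that, for $\delta$ small enough, every such set $Z$ satisfies
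\[
\int_{\cG(Z)}e\leq\frac12\int_{\cG_{L_0}(Z)}e.
\]
Here, either $e=\ell^{-2}|\nabla^2u|^2$ for a solution $u$ of the heat equation, or $Z$ is of cone type and $e=|\Rm|^2$.
\end{lemma}

\begin{proof}
For a neck $(z,s)$, a large number $L$, and a constant $C_3$ to be chosen, set
\[
\mathcal{C}=\hB(z,Ls)\cap\{as<\ell\leq C_1s\},\qquad\mathcal{B}=\hB(z,C_3Ls)\cap\{s/L\leq\ell\leq Ls\}.
\]
We first show that for $\delta\leq\delta(L)$ we have
\begin{equation}\label{onescale}
\int_{\mathcal{C}}e\leq\frac{C}{(\log L)^2}\int_{\mathcal{B}}e,
\end{equation}
with $C$ independent of $L$.

Consider rescaled necks with $\delta_i\to0$. Let $h_i$ be the constant multiple of $\nabla^2u_i$, or of $\Rm$, for which the integral over $\mathcal{B}_i$ becomes $1$. If that integral vanishes, there is nothing to prove. On the model, let $\chi$ be the product of a cutoff function of $\log b/\log L$ and a cutoff function of $(|\pi|^2+|t|)/L^2$. By Lemma \ref{lem_conv}(a), we can arrange that $\chi=1$ on the limit of the sets $\mathcal{C}_i$, that $\chi$ is supported in $\{L^{-1/2}\leq b\leq L^{1/2},\ |\pi|^2+|t|\leq C_4L^2\}$, and that
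\[
b|\nabla\chi|+b^2|\Box\chi|\leq\frac{C}{\log L}.
\]
Let $U=\{\frac12L^{-1/2}<b<2L^{1/2},\ |\pi|^2+|t|<2C_4L^2\}$. For suitable $C_3$, every compact subset of $U$ is mapped into $\mathcal{B}_i$ for $i$ large. By interior estimates, $h_i$ subconverges smoothly on $U$ to a solution of $Ph=0$. In the curvature case this uses the equation $(\nabla_t-\Delta)\Rm=\Rm*\Rm$ and the flatness of the cone, and the Bianchi identity gives in addition $dh=0$. Thus
\[
b^2|P(\chi h)|\leq\frac{C}{\log L}\big(|h|+b|\nabla h|\big),
\]
and in the curvature case $b|d(\chi h)|\leq C|h|/\log L$. Apply Lemma \ref{lem_hardy} (Hardy-type inequalities) to $\chi h$, letting $t_1\to0$ on cones, and remove $\nabla h$ by the Caccioppoli inequality. This bounds the integral of $b^{-2}|h|^2$, respectively $|h|^2$, over $\{\chi=1\}$ by $C(\log L)^{-2}$. Finally, $h_i$ is uniformly bounded on $\mathcal{C}_i$ by interior estimates, since the required backward neighbourhoods lie in $\mathcal{B}_i$. So by Lemma \ref{lem_conv}(b) no mass is lost from $\mathcal{C}_i$ in the limit. This proves \eqref{onescale}.

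To sum these estimates, we may assume that $Z$ is finite. For each scale $s$, go through the necks of that scale in order of decreasing time. Keep a neck unless its center is within distance $Ls/2$ of the center of one already kept. The sets $\mathcal{C}$ of the kept necks cover $\cG(Z)$. By doubling, any point lies in at most $C$ of the sets $\mathcal{B}$ of each scale, and at most $C\log L$ scales are possible. Summing \eqref{onescale} yields
\[
\int_{\cG(Z)}e\leq\frac{C}{\log L}\int_{\cG_{C_3L}(Z)}e,
\]
and we conclude by fixing $L$ large.
\end{proof}

\subsection{Packing estimate for necks}

A \emph{neck family at scale $s$}, where $s$ is dyadic, is a finite set $\cF$ of diameter at most $s$, together with dyadic radii $r_z\leq s$ for $z\in\cF$. We require that $(z,r)$ is a $\delta$-neck, of one fixed type, for all $z\in\cF$ and all dyadic $r\in[r_z,s]$. Define
\[
\rho(y)=\min_z\big(r_z+d(z,y)\big).
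\]
For cylinder type the minimum is over all $z\in\cF$. For cone type it is only over those with $\tf(z)\geq\tf(y)$, and $\min\emptyset=\infty$. Thus $\rho(y)\leq\rho(y')+d(y,y')$, provided for cone type that $\tf(y')\geq\tf(y)$. For dyadic $r\leq s$ let
\[
\cA_r=\{r/2\leq\rho<r\}\cap\{\ell\leq ar\},
\]
and let $N_r$ be the largest cardinality of an $r$-separated subset of $\cA_r$. These sets form the inner boundary of the region controlled by the necks.

\begin{proposition}[packing estimate]\label{prop_pack}
There is a constant $A=A(n,Y)$ such that, for $\delta$ small enough, every neck family at scale $s$ satisfies $\sum_{r\leq s}N_rr^{n-2}\leq As^{n-2}$.
\end{proposition}

\begin{proof}
We will choose $A\geq1$, then $L\geq L_0+6$, then $\kappa\leq1/20$, and then $\Lambda$ and $\delta$ by Lemma \ref{lem_split} (splitting maps). Constants $C$ do not depend on these choices. We argue by induction on $s/\min r_z$. If this ratio is $1$, then all $\cA_r$ are empty.

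Rescale so that $s=1$. Let $\cD$ be the union of $r$-separated sets $\cD_r\subseteq\cA_r$ of cardinality $N_r$. For $y\in\cD_r$ write $r(y)=r$, and let $z(y)\in\cF$ be a point that realizes $\rho(y)$. We have to bound the total mass of $\mu=\sum_{y\in\cD}r(y)^{n-2}\delta_y$.

\begin{claim}[growth bound]\label{cl_growth}
For every point $w$ and every dyadic $r\leq1$,
\[
\mu\big(\{y\in B(w,4r):r(y)\leq r\}\big)\leq CAr^{n-2}.
\]
In particular, $\mu(\cD)\leq CA$.
\end{claim}

\begin{proof}
There are at most $C$ such points with $r(y)=r$. For the others, $z(y)$ lies in $B(w,5r)$ and has radius less than $r/2$. Divide these centers into at most $C$ neck families at scale $r/2$. The function $\rho$ of the family containing $z(y)$ has the same value at $y$ as the original one. Hence the induction hypothesis for these families gives the claim.
\end{proof}

Let $z_0$ be a point of $\cF$ with the largest time, and set $\Omega=\hB(z_0,L)$ and $\bar\rho=\min(\rho,1)$. Let $u$ be the map provided by Lemma \ref{lem_split}(a) for $(z_0,1)$. It is $\Lambda$-admissible for every neck in $Z=\{(z,r):z\in\cF,\ r_z\leq r\leq1\}$.

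\begin{claim}[Hessian bound]\label{cl_hess}
We have $\int_\Omega\bar\rho^{-2}|\nabla^2u|^2\leq CA\kappa$.
\end{claim}

\begin{proof}
Set $\mathcal{H}=\bigcup_r\cA_r\cup(\Omega\cap\{\rho\geq1\})$. The set $\cA_r$ is covered by the balls $B(y,r)$ with $y\in\cD_r$. Its intersection with such a ball lies in $\hB(z,3r)$, where $z$ is a latest point of $\cF\cap B(y,2r)$ with $r_z\leq r$. Applying Lemma \ref{lem_split}(b) to these necks and to $(z_0,1)$, we get
\begin{equation}\label{holes}
\int_{\mathcal{H}}\bar\rho^{-2}|\nabla^2u|^2\leq C\kappa\big(1+\mu(\cD)\big)\leq CA\kappa.
\end{equation}
Any point with $r/2\leq\rho<r\leq1$ lies in $\hB(z,r)$ for some $(z,r)\in Z$. So it satisfies $\ell\leq C\rho$, and it belongs to $\cA_r$ or to $\cG(Z)$. On the other hand, $\cG_{L_0}(Z)\subseteq\Omega$, and $\rho\leq2L_0^2\ell$ on $\cG_{L_0}(Z)$. By Lemma \ref{lem_abs} (absorption), we infer that
\[
\int_{\Omega\setminus\mathcal{H}}\frac{|\nabla^2u|^2}{\bar\rho^2}
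\leq C\int_{\cG(Z)}\frac{|\nabla^2u|^2}{\ell^2}
\leq C\int_{\cG_{L_0}(Z)\setminus\cG(Z)}\frac{|\nabla^2u|^2}{\ell^2}
\leq C\int_{\mathcal{H}}\frac{|\nabla^2u|^2}{\bar\rho^2}.
\]
Together with \eqref{holes}, this proves the claim.
\end{proof}

For $y\in\cD$ set
\[
\mathcal{E}(y)=\int_{\Omega\cap\{\tf\leq\tf(z(y))-r(y)^2\}}K(z(y);\cdot)\,|\nabla^2u|^2.
\]
Call $y$ \emph{good} if $\mathcal{E}(y)\leq1/10$, and \emph{bad} otherwise.

Fix a point $w$, and consider those $y$ for which $w$ lies in the domain of this integral. Then $D=d(z(y),w)$ satisfies $D\geq r(y)$, $\rho(w)\leq2D$ and $d(y,w)\leq2D$. Group these points according to the dyadic size of $D$. By \eqref{kernel} and Claim \ref{cl_growth},
\[
\sum_yr(y)^{n-2}K(z(y);w)\leq CA+CA\sum_{\rho(w)/4<r\leq1}r^{-n}r^{n-2}\leq CA\,\bar\rho(w)^{-2}.
\]
So Fubini's theorem and Claim \ref{cl_hess} yield
\begin{equation}\label{bad}
\mu(\{\textrm{bad points}\})\leq10\int\mathcal{E}\,d\mu\leq CA^2\kappa.
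\end{equation}

\begin{claim}[nondegeneration]\label{cl_nondeg}
If $L$ is large and $\kappa$ is small, then for every good point $y$, with $z=z(y)$, and every $r\in[r(y),1]$ we have $\int|T|\,d\nu_{z;\tf(z)-r^2}\leq1/2$.
\end{claim}

\begin{proof}
Let $\tau_*$ be the first time at which Brownian motion starting at $z$ leaves $B(z_0,L)$. By the strong Markov property and \eqref{conc}, for $L$ large we have
\[
\PP_z[\tau_*\leq2]\leq2\,\PP_z[d(z,X_2)\geq L/2]\leq C/L.
\]
Since $|\nabla u|^2\leq k$, the first identity in \eqref{bochner} gives
\[
2\,\EE_z\int_{\tau_*\wedge2}^2|\nabla^2u|^2(X_\tau)\,d\tau\leq k\,\PP_z[\tau_*\leq2]\leq C/L.
\]
Moreover, \eqref{kernel} and the choice of $u$ provide a time $\tau_1\in[1,2]$ with $\EE_z|T|(X_{\tau_1})\leq C\kappa+C/L$. By the inequality in \eqref{bochner}, we conclude that
\[
\EE_z|T|(X_{r^2})\leq\EE_z|T|(X_{\tau_1})+2\,\EE_z\int_{r^2}^{\tau_1}|\nabla^2u|^2(X_\tau)\,d\tau\leq2\mathcal{E}(y)+C\kappa+C/L.\qedhere
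\]
\end{proof}

To each good point $y$ we now associate a box $Q_y$. For cylinder type, $Q_y$ is the ball of radius $ar(y)$ around $u(y)$ in $\R^{n-2}$. For cone type, $Q_y\subset\R^{n-4}\times\R$ is the product of the ball of radius $ar(y)$ around $u(y)$ with the time interval
\[
[\tf(y)+a^2r(y)^2,\ \tf(y)+2a^2r(y)^2].
\]
In both cases $Q_y$ has volume $c\,r(y)^{n-2}$, and all boxes lie in a set of diameter at most $C$. We will show that each point lies in at most two boxes.

Suppose that $Q_y$ meets $Q_{y'}$, where $r(y')\leq r(y)$. Let $r\geq r(y)$ be the smallest dyadic number with $d(y,y')\leq4r$, and note that $r\leq1$. Let $z$ be the center associated with the later of the two points. Then $(z,r)\in Z$ and $y,y'\in\hB(z,6r)$. By Claim \ref{cl_nondeg} we can apply Lemma \ref{lem_split}(c), which gives
\[
d(y,y')\leq6C_2a\,r(y)+\kappa r\leq r/10.
\]
By minimality, $r=r(y)$. If $r(y')=r$, then $y=y'$, because $\cD_r$ is $r$-separated. If $r(y')\leq r/4$, then for cone type the position of the time intervals forces $\tf(y')\geq\tf(y)$. So for both types we get
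\[
\rho(y)\leq\rho(y')+d(y,y')<r/4+r/10,
\]
which contradicts $y\in\cA_r$. Hence distinct intersecting boxes have radii in the ratio $1:2$, and no point lies in three boxes.

It follows that the good points have total mass at most some constant $C_5=C_5(n,Y)$. We choose $A=C_5+1$, and $\kappa$ so small that the right hand side of \eqref{bad} is at most $1$. Then $\mu(\cD)\leq A$, which closes the induction.
\end{proof}

\subsection{Proof of the codimension four estimate}

We fix $\delta=\delta(n,Y)$ so small that Lemma \ref{lem_abs} (absorption) and Proposition \ref{prop_pack} (packing estimate) apply. Let $\cG^{\rm cone}$ and $\cG^{\rm cyl}$ be the sets $\cG(Z)$ formed with all $\delta$-necks of the respective type, and let $\cW$ be the complement of their union. By Lemma \ref{lem_conv} and Shi's estimates, for $\delta$ small enough we have $|\Rc|\geq c\ell^{-2}$ on $\cG^{\rm cyl}$, while $\ell^2|\Rm|$ is as small as we like on $\cG_{L_0}(Z)$ for $Z$ of cone type. So we can also assume that
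\begin{equation}\label{cylpart}
|\Rm|^2\leq C|\Rc|^2\ \textrm{ on }\cG^{\rm cyl},\qquad\cG^{\rm cyl}\cap\cG_{L_0}(Z)=\emptyset\ \textrm{ for $Z$ of cone type}.
\end{equation}
We will prove the following local form of Theorem \ref{thm_codim}.

\begin{theorem}[sharp codimension four estimate; restated]\label{thm_local}
There are constants $s_0>0$ and $C<\infty$, depending only on $n$ and $Y$, such that for all $x\in P^*$, $s\leq s_0$ and $\eps>0$ we have
\begin{gather}
\int_{B(x,s)\cap(\cW\cup\{\ell\leq\eps\})}\max(\ell,\eps)^{-4}\leq Cs^{n-2},\label{loc1}\\
\int_{B(x,s)}\big(|\Rm|^2-C|\Rc|^2\big)_+\leq Cs^{n-2}.\label{loc2}
\end{gather}
\end{theorem}

This implies Theorem \ref{thm_codim}. Indeed, $P^*$ is covered by $C$ balls of radius $s_0/2$, which gives \eqref{L2} and the volume bound. For the covering, take a maximal $\eps$-separated subset of $\cS_\eps\cap P^*$. The balls of radius $\eps/2$ around its points are disjoint and, by \eqref{lip}, lie in $\{\ell\leq C\eps\}$. So by \eqref{vol} and \eqref{loc1} there are at most $C\eps^{2-n}$ of them.

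\begin{proof}
We first choose constants. There are $\delta',\theta\in(0,\delta)$ such that
\begin{equation}\label{stable}
(y',r)\textrm{ is a $\delta'$-neck and }d(y,y')<\theta r\quad\Rightarrow\quad(y,r)\textrm{ is a $\delta$-neck}.
\end{equation}
Indeed, if the rescaled distance between two base points tends to zero, then so do their time difference and the $W_1$-distance between their conjugate heat kernels at every negative time. By (B1), the two sequences then have the same limit.

Next, fix $\xi\leq\delta'/2$ so small that $\ell(y)\geq cr$ whenever $y$ is $2\xi$-close to $\R^n$ at scale $r$. This is possible by convergence of the entropy and $\eps$-regularity. Let $\sigma$ be a small dyadic number, to be fixed below. By (B2), there is a dyadic number $\eta\leq\min(\sigma,\xi,a\theta/2)$ with the following property. Suppose that $r\leq\eta^2$ is dyadic, that $(y,r)$ is not a $\delta'$-neck, and that
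\begin{equation}\label{pinch}
\ell(y)\leq\eta r,\qquad\cN_y(\eta r^2)\leq\cN_y(r^2/\eta)+\eta.
\end{equation}
Then $y$ is not $\xi$-close to $\R^n$ or to a model at any scale in $[\sigma r,r]$. For otherwise, if $\eta$ is small, self-similarity would make $y$ $2\xi$-close to the same flow at scale $r$, and both cases are excluded.\\

Let $\omega$ be the measure with density $\max(\ell,\eps)^{-4}$. Define $\Phi(E)$ as the supremum of $s^{2-n}\omega(\Sigma)$ over all dyadic $s\leq\eta^2$ and all measurable sets $\Sigma\subseteq\cW\cup\{\ell\leq\eps\}$ within distance $1/10$ of $P^*$ such that
\[
\mathrm{diam}\,\Sigma\leq s,\qquad\cN_y(s^2/\eta)\geq-E\ \textrm{ for all }y\in\Sigma.
\]
Note that $\Phi(E)\leq C\eps^{-4}$ is finite, and that $\Phi(E)=0$ for $E<0$. We will show that
\begin{equation}\label{recursion}
\Phi(E)\leq C\sigma^{1/2}\Phi(E)+C(\eta)\big(1+\Phi(E-\eta)\big),
\end{equation}
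where the first constant does not depend on $\sigma$ or $\eta$. We can then fix $\sigma$ to absorb the first term, and iterate. Since the entropy is bounded below, this proves \eqref{loc1}.

Consider such a pair $s,\Sigma$, and let $\eps'$ be the smallest dyadic number $\geq\eps/(a\theta)$. If $s\leq\eps'$, then $\omega(\Sigma)\leq Cs^{n-2}$ by \eqref{vol}. Otherwise, for $y\in\Sigma$ let $r_y$ be the largest dyadic $r\in(\eps',s]$ for which $(y,r)$ is not a $\delta$-neck, and let $r_y=\eps'$ if there is none. Successively select a point with largest $r_y$ among those not yet covered by the balls $B(y',\theta r_{y'})$ of the points already selected. This produces a finite set $\Sigma_0$ whose balls cover $\Sigma$, and distinct points of $\Sigma_0$ satisfy $d(y,y')\geq\theta\max(r_y,r_{y'})$.

\begin{claim}[content of the covering]\label{cl_content}
We have $\sum_{y\in\Sigma_0}r_y^{n-2}\leq Cs^{n-2}$, where $C$ does not depend on $\sigma$ or $\eta$.
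\end{claim}

\begin{proof}
There are at most $C$ points with $r_y\geq s/2$. The others, equipped with the radii $2r_y$, form two neck families at scale $s$, one of each type. Consider one of them. Its function $\rho$ satisfies $\theta r_y\leq\rho(y)\leq2r_y<s$ at each of its points $y$. Let $r\leq s$ be the dyadic number with $r/2\leq\rho(y)<r$.

We claim that $y\in\cA_r$. If $\ell(y)\leq\eps$, this holds because $\eps\leq a\theta r_y\leq ar$. If $y\in\cW$, it holds by the definition of $\cW$, because $y\in\hB(z,r)$ for some $\delta$-neck $(z,r)$.

The points of the family in $\cA_r$ are $(\theta r/4)$-separated and have $r_y\leq r/\theta$. So there are at most $CN_r$ of them, and the claim follows from Proposition \ref{prop_pack} (packing estimate).
\end{proof}

Now fix $y\in\Sigma_0$, set $r=r_y$, and split $\Sigma\cap B(y,\theta r)$ into three parts.

The first part consists of the points where $\max(\ell,\eps)\geq\eta r$. Its measure is at most $C\eta^{-4}r^{n-2}$. If $r=\eps'$, then it is the entire set, so from now on we can assume that $(y,r)$ is not a $\delta$-neck.

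The second part consists of the remaining points $y'$ with $\cN_{y'}(\eta r^2)\geq-E+\eta$. Dividing it into $C(\eta)$ sets of diameter at most $\eta r$, we see that its measure is at most $C(\eta)\Phi(E-\eta)r^{n-2}$.

The points $y'$ of the third part satisfy \eqref{pinch}, since $\cN_{y'}(r^2/\eta)\geq-E$. By \eqref{stable}, they are not $\delta'$-necks at scale $r$. By the choice of $\eta$ and (B3), this part is covered by $C\sigma^{5/2-n}$ sets of diameter at most $\sigma r$. So its measure is at most
\[
C\sigma^{5/2-n}\Phi(E)(\sigma r)^{n-2}=C\sigma^{1/2}\Phi(E)r^{n-2}.
\]
Summing over $\Sigma_0$ and using Claim \ref{cl_content}, we obtain \eqref{recursion}, and hence \eqref{loc1}.\\

It remains to prove \eqref{loc2}, for which we decrease $s_0$. Letting $\eps\to0$ in \eqref{loc1} gives
\[
\int_{\cW\cap B(x,2s)}|\Rm|^2\leq\int_{\cW\cap B(x,2s)}\ell^{-4}\leq Cs^{n-2}.
\]
In view of \eqref{cylpart}, it thus suffices to bound
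\[
J(\lambda)=\int_{\cG^{\rm cone}\cap B(x,\lambda)}|\Rm|^2
\]
for some $\lambda\in[s,2s]$. Let $Z$ be the set of all $\delta$-necks $(z,r)$ of cone type with $r\leq s$ for which $\hB(z,r)$ meets $B(x,\lambda)$. Points of $\cG^{\rm cone}\cap B(x,\lambda)$ outside $\cG(Z)$ have $\ell>as$, so they contribute at most $Cs^{n-2}$. The set $\cG_{L_0}(Z)$ is disjoint from $\cG^{\rm cyl}$ and contained in $B(x,Cs)$. Moreover, its points satisfy $d(x,\cdot)\leq\lambda+2L_0^2\ell$. Hence Lemma \ref{lem_abs} (absorption) gives
\[
J(\lambda)\leq Cs^{n-2}+\frac12J(\lambda)+\frac12\int_{B(x,Cs)}1_{\{\lambda\leq d(x,\cdot)\leq\lambda+2L_0^2\ell\}}\,\ell^{-4}.
\]
By \eqref{L3}, the average of the last integral over $\lambda\in[s,2s]$ is at most
\[
Cs^{-1}\int_{B(x,Cs)}\ell^{-3}\leq Cs^{n-2}.
\]
Thus $J(\lambda)\leq Cs^{n-2}$ for some $\lambda\in[s,2s]$, which finishes the proof of the theorem.
\end{proof}

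\section{Brownian motion and weak solutions}\label{sec_BM}

\subsection{Proof of the hitting estimate}

We keep the normalization of the previous section. As in \cite{CH2}, we compare hitting probabilities with occupation times.

\begin{proof}[Proof of Theorem \ref{thm_hit}]
We may assume that $r_0\leq1/10$, and that $\eps\leq cr_0$ for a small constant $c$. Let $\tau_*$ be the first time at which $X_\tau$ hits the closure of $\cS_\eps\cap P^*$. By \eqref{conc}, Brownian motion starting at a point $y$ of this closure spends an expected time of at least $\eps^2/2$ in $B(y,C\eps)$ during the interval $[0,\eps^2]$. Let $V$ be the union of these balls. The strong Markov property gives
\[
\frac{\eps^2}{2}\,\PP_{x_0}[\tau_*\leq1]\leq\EE_{x_0}\int_0^{1+\eps^2}1_V(X_\tau)\,d\tau\leq\int_{V\cap\{\tf<0\}}K(x_0;\cdot).
\]
By \eqref{lip}, on $V$ we have $\ell\leq C\eps$ and $d(x_0,\cdot)\geq cr_0$. By \eqref{loc1}, we have $|V\cap B(x_0,s)|\leq C\eps^4s^{n-2}$ for all $s$, where for $s\geq s_0$ we use a covering of $P^*$. Summing over dyadic annuli and using \eqref{kernel}, we obtain
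\[
\int_{V\cap\{\tf<0\}}K(x_0;\cdot)\leq C\sum_{s\geq cr_0}s^{-n}\eps^4s^{n-2}\leq C\,\frac{\eps^4}{r_0^2}.
\]
This proves \eqref{hit}.

The same summation, with \eqref{loc2} in place of \eqref{loc1}, gives
\[
\int_{P^*\cap\{\tf<0\}\setminus B(x_0,cr_0)}\big(|\Rm|^2-C|\Rc|^2\big)_+K(x_0;\cdot)\leq Cr_0^{-2}.
\]
On $B(x_0,cr_0)$ we have $|\Rm|^2\leq Cr_0^{-4}$, and Brownian motion spends time at most $r_0^2$ there. Finally, the equation $\Box R=2|\Rc|^2$ yields
\[
2\,\EE_{x_0}\int_0^1|\Rc|^2(X_\tau)\,d\tau=R(x_0)-\EE_{x_0}[R(X_1)]\leq Cr_0^{-2}.
\]
Adding these three estimates proves \eqref{L2path}.
\end{proof}

\subsection{Ricci limit flows}

Let $\cX$ be a noncollapsed Ricci limit flow, with regular part $\cR$ and embeddings $\psi_i$ as in (B1). Its curvature scale is defined using parabolic balls that are relatively compact in $\cR$. Brownian motion and stochastic parallel transport on $\cX$ were constructed in \cite[Section 3.2]{CH2}. By \cite[Corollary 1.5 and Theorem 1.1]{CH2}, Brownian motion starting at a regular point stays in $\cR$, and \eqref{grad} holds at regular points.

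\begin{proof}[Proof of Corollary \ref{cor_lim}]
Let $x_0\in\cR$ and $x_i=\psi_i(x_0)$. For $i$ large we have $\cN_{x_i}(r^2)\geq-Y-1$ and $r_{\Rm}(x_i)\geq r_0/2$. With probability arbitrarily close to one, the path $(X_\tau)_{\tau\leq r^2}$ stays in a fixed compact subset of $\cR$, where the generators converge smoothly. So the Brownian motions starting at $x_i$, pulled back by $\psi_i$, converge in law to the one starting at $x_0$.

Each time-slice of $\cX$ is the completion of the length metric on its regular part \cite[Theorem 2.4]{Bam3}. Hence the limit superior of the $W_1$-distances between conjugate heat kernels is at most their $W_1$-distance in $\cX$. So each regular point of $P^*(x_0;r)$ has a neighbourhood, relative to $\{|\tf-t_0|\leq r^2\}$, that is mapped into $P^*(x_i;r)$ for $i$ large. Moreover, noncollapsed parabolic balls of bounded curvature converge smoothly. By this and \eqref{lip}, each regular point of $\cS_\eps$ has a neighbourhood that is mapped into $\cS_{C\eps}$ for $i$ large. Thus \eqref{hit} and \eqref{L2path} pass to the limit, by the portmanteau theorem and Fatou's lemma.

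Now let $x\in\cX_t$ be arbitrary. The singular set has $\nu_{x;t-\tau}$-measure zero for each $\tau>0$. So by the Markov property, Brownian motion starting at $x$ lies in $\cR$ at all positive times. Since parallel transport is isometric, we can define $|\nabla^\parallel F|$ by transporting all gradients to $X_{\tau_1}$. At regular starting points this is the usual quantity.

By the Markov property again, the functions $y\mapsto\EE_y[F]$ and $G(y)=\EE_y[|\nabla^\parallel F|]$ are heat flows of bounded measurable functions on $\cX_{t-\tau_1}$. They are therefore continuous on $\cX_t$, by the gradient property in the definition of metric flows \cite[Definition 3.2]{Bam2}. Integrating \eqref{grad} along almost minimizing curves in $\cR_t$, and using density of $\cR_t$, we see that $\EE_\bullet[F]$ is Lipschitz on the $d_t$-ball of radius $s$ around $x$, with constant at most the supremum of $G$ on the ball of radius $3s$. Letting $s\to0$ gives \eqref{gradall}.
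\end{proof}

\begin{remark}[optimality]\label{rem_sharp}
For $n\geq4$, the static flat orbifold $T^{n-4}\times T^4/\{\pm1\}$ is a noncollapsed limit of closed Ricci-flat manifolds, by the Kummer construction. Near the singular set, $r_{\Rm}$ is the distance to that set, and along Brownian paths this distance is a four-dimensional Bessel process. Started at $r_0$, such a process reaches $\eps<r_0/2$ within time $r_0^2$ with probability at least $c(\eps/r_0)^2$. This remains true if the path is required to stay within distance $Cr_0$ of its starting point. Since estimates of the form \eqref{hit} pass to the limit, no better bound holds for smooth flows.
\end{remark}

\begin{remark}[collapsing]\label{rem_coll}
Consider Ricci flows of the form $h_t+\eps^2e^{2\phi_t}d\vartheta^2$ on $N\times S^1$, where $N$ is closed and $\phi$ is nonconstant. The pair $(h_t,\phi_t)$ does not depend on $\eps$. As $\eps\to0$, the flows converge to $(N,h_t)$ with the heat operator $\partial_t-\Delta-\nabla\phi\cdot\nabla$. After pulling back by the flow of $-\nabla\phi$, this becomes the standard heat operator of a smooth family of metrics with $\partial_th=-2\Rc+2\,d\phi\otimes d\phi$. This is not a Ricci flow, so by \cite{HN} the estimate \eqref{grad} fails on the collapsed limit.
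\end{remark}

\end{document}
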